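\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\be}{\mathbf e}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\bbr}[1]{\llbracket #1\rrbracket}
\newcommand{\convdist}{\stackrel{\mathrm d}{\rightarrow}}

\begin{document}
\title[The scaling limit of random Tamari intervals]{The scaling limit of random Tamari intervals and random synchronized intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(P_n,Q_n)$ be a uniformly random interval of the Tamari lattice of size $n$. With heights divided by $(3/4)^{1/4}n^{3/4}$, this pair of Dyck paths converges in distribution, for the uniform topology, to $(h/3,h)$, where $h$ is a random continuous function built from the Brownian snake. It follows that each tree of the minimal Schnyder wood of a uniform simple triangulation has a scaling limit. The proof labels the edges of a blossoming tree by winding numbers. Heights in the two paths are then exactly given by counts of weak and of strict records of the labels. For synchronized intervals we obtain the same limit, with $1/2$ in place of $1/3$.
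\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Our main result needs only a few definitions, so we give it first. A \emph{Dyck path} of size $n$ is a nonnegative walk from $0$ to $0$ with $2n$ steps $\pm1$, viewed as a piecewise linear function on $[0,2n]$. Number its up-steps $1,\dots,n$. For a Dyck path $P$, let $p(i)\ge i$ be the last up-step that precedes the down-step matched with the $i$'th up-step. Define $q(i)$ from a Dyck path $Q$ in the same way. The pair $(P,Q)$ is a \emph{Tamari interval} if $p(i)\le q(i)$ for all $i$. This is equivalent to the usual definition by rotations; see \cite{HT} or \cite{BFP}. The interval is \emph{synchronized} if, in addition, $q(i)=i$ whenever $p(i)=i$.

\begin{thm}\label{thm:main}
Let $(P_n,Q_n)$ be a uniformly random Tamari interval of size $n$, and set $\kappa=3$ and $c=(3/4)^{1/4}$. Alternatively, let it be a uniformly random synchronized interval of size $n$, and set $\kappa=2$ and $c=(3/8)^{1/4}$. In both cases, as $n\to\infty$,
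\[
\frac1{c\,n^{3/4}}\big(P_n(2nt),Q_n(2nt)\big)_{0\le t\le1}\convdist\big(h(t)/\kappa,\ h(t)\big)_{0\le t\le 1}
\]
for the topology of uniform convergence, where $h$ is the random continuous function defined in Section~\ref{sec:limit}.
\end{thm}

Chapoton \cite{Cha} proved that the number of Tamari intervals of size $n$ is
\begin{equation}\label{eq:chapoton}
\frac{2}{n(n+1)}\binom{4n+1}{n-1},
\end{equation}
which is also the number of rooted simple triangulations with $n$ inner vertices. Bernardi and Bonichon \cite{BB} gave a bijection between the two families, in which $P$ is the contour path of one of the three trees of the minimal Schnyder wood of the triangulation. Theorem~\ref{thm:main} therefore has the following consequence.

\begin{cor}\label{cor:schnyder}
Let $S_n$ be any one of the three trees of the minimal Schnyder wood of a uniformly random rooted simple triangulation with $n$ inner vertices. The contour function of $S_n$, parametrized by $[0,1]$ and divided by $(3/4)^{1/4}n^{3/4}$, converges in distribution to $h/3$. In particular, with this scaling of distances and the uniform measure on its vertices, $S_n$ converges in distribution to the real tree coded by $h/3$, in the Gromov--Hausdorff--Prokhorov sense.
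\end{cor}

The closest earlier work is by Chapuy \cite{Chapuy}. By solving equations with catalytic variables, he showed that the height of either path at a uniformly random abscissa is of order $n^{3/4}$, identified its limit law, and found the ratio $1/3$. These results concern a single random abscissa. They leave open the question of whether the paths themselves, or the Schnyder trees, have a scaling limit. Theorem~\ref{thm:main} answers this question, which to our knowledge had remained open. It also gives limit laws for quantities, such as the maximal height, that one-point estimates do not reach.

In a related direction, Contat and Curien \cite{CC} proved that fully parked trees, which are decomposition trees of positive catalytic equations, converge to one of the self-similar Markov trees of Bertoin, Curien and Riera \cite{BCR} when the catalytic parameter is large. We work at fixed size, and we follow two coupled trees together with their plane order. We expect $h$ to code a conditioned version of their limit tree, but we neither prove nor use this. We also do not treat the joint law of the three Schnyder trees.

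\subsection{The limit}\label{sec:limit}
Let $\be$ be a standard Brownian excursion. Let $(\cT,d)$ be the real tree that it codes, with $d(s,t)=\be(s)+\be(t)-2\min_{[s,t]}\be$, and let $\mu$ be the image of Lebesgue measure on $\cT$. Given $\be$, let $Z$ be the continuous centred Gaussian process with $\mathrm{Cov}(Z(s),Z(t))=\min_{[s,t]}\be$. Thus $Z$ is a Brownian motion indexed by $\cT$. For $x,y\in\cT$, write $\check Z(x,y)$ for the minimum of $Z$ on the segment of $\cT$ from $x$ to $y$, and set
\[
\Lambda_\eps(x)=\frac1{2\eps}\,\mu\big\{y\in\cT:\ Z(y)-\check Z(x,y)\le\eps\big\}.
\]

Given $(\be,Z)$, let $x_1,x_2,\dots$ be independent with law $\mu$. Any three of these points span a tripod. The minima of $Z$ on its three arms are almost surely distinct, since the increments along the arms are independent Brownian motions. So among any three indices there is exactly one pair, say $\{i,j\}$, for which
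\[
\check Z(x_i,x_j)>\check Z(x_i,x_l)=\check Z(x_j,x_l).
\]
Let $\cR_m$ be the rooted binary tree with leaves $1,\dots,m$ in which, for every such triple, $i$ and $j$ have a common ancestor that is not an ancestor of $l$. This is the shape spanned by $x_1,\dots,x_m$ in the Brownian cactus of \cite{CLM}. Each branch point of $\cR_m$ is also a branch point of $\cR_{m+1}$. Order the two children of every branch point by an independent fair coin. The left-to-right order of the leaves defines a random total order $\prec$ on the positive integers.

\begin{prop}\label{prop:limit}
\textup{(i)} As $\eps\to0$, $\Lambda_\eps(x_i)$ converges in $L^1$ to a limit $\Lambda(x_i)$.

\textup{(ii)} List $1,\dots,m$ as $i_1\prec\dots\prec i_m$. Let $h_m$ be the piecewise linear function on $[0,1]$ with $h_m(0)=h_m(1)=0$ and $h_m(j/(m+1))=\Lambda(x_{i_j})$ for $1\le j\le m$. Almost surely, $h_m$ converges uniformly to a continuous function $h$.
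\end{prop}

We prove this together with Theorem~\ref{thm:main}. The mean height of $h$ is positive, and is computed in Appendix~\ref{sec:constants}.

\subsection{Labels and windings, and an overview of the proof}
Our method comes from the proof by Addario-Berry and Albenque \cite{ABA} that simple triangulations converge to the Brownian map. They read the lengths of canonical oriented paths from the labels of a Poulalhon--Schaeffer blossoming tree \cite{PS}, and they bound the difference from true distances by a winding number. They deal with the asymmetry of the labelled tree by \emph{symmetrization}: children are permuted, at a well-chosen set of vertices, in a way that preserves the law. We use the same labelled trees, and their theorem on convergence to the Brownian snake.

The link with Tamari intervals is a bijection of Fang, Fusy and Nadeau \cite{FFN}, in which the blossoming tree is drawn as a meander along a line. (A related rewiring of general catalytic decompositions is due to Duchi and Schaeffer \cite{DS}.) In this drawing the label is itself a winding number. The proof then has four steps.

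\begin{enumerate}
\item[1.] \textbf{Ancestors are records.} Root the blossoming tree at the edge corresponding to an up-step $f$. The ancestors of $f$ in $Q$ are the edges, of the appropriate parity, at which the winding attains its running minimum. The ancestors in $P$ are those at which the minimum is strict.
\item[2.] \textbf{Labels approximate heights.} We reverse the lists of children at those vertices where the running minimum has a given parity. This turns the records into the vertices of label zero, whose number is close to a functional of the snake. It also explains the ratio $1/\kappa$. The transformation is a discrete, tree-indexed form of L\'evy's theorem on reflected Brownian motion; compare \cite{AL}.
\item[3.] \textbf{The order is given by coins.} The law of the upper tree is invariant under symmetrization. So the plane order of any finite sample is uniform, given its shape.
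\item[4.] \textbf{Tightness.} Successive ancestors of $f$ are separated by independent heavy-tailed pieces of the blossoming tree. Long branches therefore carry much mass, and by symmetrization they carry it on both sides.
\end{enumerate}

\subsection{Outline}
Section~\ref{sec:trees} views an interval as a pair of plane trees and proves the invariance in step 3. Section~\ref{sec:winding} establishes step 1 and describes the law of the blossoming tree. Section~\ref{sec:explore} gives two estimates that handle the conditioning on the size. Steps 2 and 4 occupy Sections~\ref{sec:heights} and~\ref{sec:tight}, and Section~\ref{sec:proof} concludes. The two families are treated together throughout.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. When referring to vertices, edges or steps, $[u,v]$, $(u,v]$ and so on denote intervals of integers. The letter $C$ denotes a finite absolute constant whose value may change. We set
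\[
\alpha_n=c\,n^{3/4},\qquad \beta_n=n/\alpha_n=n^{1/4}/c .
\]
The set of \emph{steps} is $\cS=\{-1,0,1\}$ for general intervals and $\cS=\{-1,1\}$ for synchronized intervals, so $|\cS|=\kappa$.

\section{Tamari intervals and plane trees}\label{sec:trees}
\subsection{Two trees on one vertex set}
We identify a Dyck path $P$ of size $n$ with the plane tree on $\{0,\dots,n\}$, rooted at $0$ and numbered in depth-first order, in which the descendants of $e$ are the elements of $(e,p(e)]$. Here $p(0)=n$. Ancestors and descendants are always strict. A pair $(P,Q)$ is an interval precisely if every $P$-ancestor of a vertex is also a $Q$-ancestor of it. It is synchronized precisely if the two trees have the same leaves.

For $e\in[n]$, let $a(e)$ be the parent of $e$ in $Q$ and $a'(e)$ its parent in $P$. Let $H_P(e)$ and $H_Q(e)$ be the depths of $e$ in the two trees, and let $d_Q$ be distance in $Q$. Write $s(e)=q(e)-e+1$ for the size of the subtree of $Q$ rooted at $e$, and put
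\[
\partial(g)=\big|\{e\in[g]:\ g\le p(e)\le q(g)\}\big|,\qquad \partial(0)=0 .
\]

\begin{fact}\label{fact:PQ}
Let $i<j$, and let $g$ be the deepest vertex of $Q$ with $i,j\in[g,q(g)]$. Then $|H_P(i)-H_P(j)|\le d_Q(i,j)+\partial(g)$.
\end{fact}
\begin{proof}
We count the $e\in[n]$ for which $[e,p(e)]$ contains exactly one of $i$ and $j$. Each such $e$ lies on the path of $Q$ from the root to $i$ or to $j$, so at most $d_Q(i,j)$ of them exceed $g$. The others satisfy $e\le g\le i\le p(e)<j\le q(g)$.
\end{proof}

\subsection{Symmetrization of the upper tree}
The \emph{symmetrization} of a plane tree is obtained by permuting the children of every vertex, together with their subtrees, independently and uniformly at random. Marks follow their vertices. The coding used in the next proof is a variant of the coding of intervals by flows on forests \cite{CCP}.

\begin{lem}\label{lem:sym}
Let $f_1,\dots,f_m$ be independent and uniform on $[n]$, and independent of $Q_n$. The law of the marked tree $(Q_n,f_1,\dots,f_m)$ is invariant under symmetrization.
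\end{lem}
\begin{proof}
Given an interval $(P,Q)$, mark each $e\in[n]$ with its number $k(e)$ of children in $P$. The marks determine $P$, since $p(e)$ is the first $j\ge e$ with $\sum_{i=e}^j(1-k(i))=1$. We claim that a plane tree $Q$ with nonnegative integer marks $k$ arises from an interval if and only if
\begin{equation}\label{eq:marks}
\sum_{i\in[e,q(e)]}(1-k(i))\ge1\qquad\text{for all }e\in[n].
\end{equation}
If $(P,Q)$ is an interval, then $[e,q(e)]$ is a disjoint union of complete subtrees of $P$, and the sum equals their number. Conversely, assume \eqref{eq:marks}. The partial sums started at $e$ increase by at most one per step, so they hit $1$ by time $q(e)$. Thus $k$ is the sequence of outdegrees of a plane tree $P$ with $p\le q$.

The interval is synchronized when the vertices with $k(e)=0$ are the leaves of $Q$. This condition and \eqref{eq:marks} are unaffected by permuting children. Finally, symmetrization is a symmetric Markov kernel on marked plane trees, so it preserves the uniform law on any finite invariant set.
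\end{proof}

\section{Blossoming trees, windings, and ancestors}\label{sec:winding}
\subsection{The tree of an interval}
Fix an interval $(P,Q)$ of size $n$. Following \cite{FFN}, let $M$ be the directed graph with vertices $0,\dots,n$ and edges indexed by $[n]$, in which edge $e$ has \emph{tail} $a(e)$ and \emph{head} $p(e)$. Note that $a(e)<e\le p(e)$.

\begin{fact}
The graph $M$ is a tree.
\end{fact}
\begin{proof}
We show by decreasing induction on $v$ that the edges in $(v,q(v)]$ connect the vertices in $[v,q(v)]$. For each child $e$ of $v$ in $Q$, the vertices in $[e,q(e)]$ are connected by induction, and edge $e$ joins $v$ to $p(e)\in[e,q(e)]$. Taking $v=0$, we see that $M$ is connected. It has $n$ edges and $n+1$ vertices.
\end{proof}

At each vertex we order the outgoing edges from \emph{inner} to \emph{outer} by increasing index, and the incoming edges from inner to outer by decreasing index. We call a directed tree with two such linear orders at each vertex a \emph{blossoming tree}. Separating the incoming edges from the outgoing edges by two buds gives the trees of \cite{PS}.

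For distinct edges $e,e'$ meeting at a vertex, define the \emph{turn} $\tau(e,e')$ as follows. It is $0$ if one edge is incoming and the other outgoing. Otherwise it is $+1$ if $e'$ is inner to $e$, and $-1$ if $e'$ is outer to $e$. For edges $e,f$, let $\bbr{e,f}=(e_0,\dots,e_r)$ be the sequence of edges on the path of $M$ that starts with $e$ and ends with $f$. Set
\[
w(e,f)=\sum_{i=1}^r\tau(e_{i-1},e_i),\qquad \check w(e,f)=\min_{g\in\bbr{e,f}}w(e,g).
\]
We call $w(e,f)$ the \emph{winding} from $e$ to $f$. To see why, place the vertices on a line, and draw edge $e$ so that it leaves its tail above the line, crosses at $e-1/2$, and reaches its head from below. Then $w(e,f)$ counts the counterclockwise half-turns of the path, with signs. We will not need this picture.

\begin{fact}\label{fact:w}
\textup{(i)} We have $w(e,f)=-w(f,e)$, and $w(e,f)=w(e,g)+w(g,f)$ for $g\in\bbr{e,f}$.

\textup{(ii)} For any three edges, $|w(e,f)-w(e,g)-w(g,f)|\le3$.

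\textup{(iii)} A path traverses two of its edges in the same direction (both from tail to head, or both from head to tail) if and only if the winding between them is even.
\end{fact}
\begin{proof}
Part (i) holds because $\tau$ is antisymmetric. In (ii), if one of the three edges lies on the path between the other two, then the expression vanishes by (i). Otherwise the three paths meet at a vertex, and the expression reduces to three turns at that vertex. For (iii), note that the direction changes exactly at the nonzero turns.
\end{proof}

\subsection{Ancestors are records}
The \emph{head side} of an edge $e$ consists of the edges in the component of $M-e$ that contains the head of $e$. The \emph{tail side} is defined likewise. Let $R(e)$ be the set of $f$ on the head side such that $w(e,g)\ge1$ for all $g\in\bbr{e,f}\setminus\{e\}$. Let $\bar R(e)$ be defined in the same way, with the weaker requirement $w(e,g)\ge0$. Define $L(e)$ and $\bar L(e)$ similarly on the tail side.

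\begin{prop}\label{prop:records}
For every $e\in[n]$,
\[
R(e)=(e,p(e)],\qquad \bar R(e)=(e,q(e)],\qquad L(e)=(a(e),e),\qquad \bar L(e)=(a'(e),e).
\]
\end{prop}
\begin{proof}
We use induction on the number of edges on the side of $e$ under consideration. Call an edge $g$ on that side an \emph{exit} if $w(e,g)=0$ and all edges strictly between $e$ and $g$ have winding at least one from $e$. The weak set of $e$ is the union of its strict set, the exits, and the weak sets of the exits on their sides away from $e$.

\emph{Head side.} By definition, $R(e)$ is the union of the sets $\{g\}\cup\bar L(g)$ over the incoming edges $g$ at $p(e)$ that are inner to $e$. These are the $g>e$ with $p(g)=p(e)$. They are obtained from $e$ by repeatedly passing to the last child in $P$, until $p(e)$ is reached. By induction $\{g\}\cup\bar L(g)=(a'(g),g]$, and these intervals tile $(e,p(e)]$. This proves the first formula.

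The edges of $(e,p(e)]$ have both ends in $[e,p(e)]$. They form a connected graph with $p(e)-e$ edges, so its vertex set is all of $[e,p(e)]$. An edge $g\notin R(e)\cup\{e\}$ touches this set in one of two ways.
\begin{itemize}
\item We have $g<e$ and $p(g)\in[e,p(e)]$. Then $g$ is a $P$-ancestor of $e$, so $p(g)=p(e)$ and $w(e,g)=-1$.
\item We have $g>p(e)$ and $a(g)\in[e,p(e)]$. Then $w(e,g)=0$. This is immediate if $a(g)=p(e)$. Otherwise the edge preceding $g$ in $\bbr{e,g}$ is in $R(e)$, while $g$ is not.
\end{itemize}
So the exits are the edges of the second kind, and they are entered through their tails. By induction, each contributes $[g,q(g)]$ to $\bar R(e)$. These intervals tile $(p(e),q(e)]$, as one sees by following any vertex of $(p(e),q(e)]$ towards the root of $Q$ until it first enters $[e,p(e)]$. This proves the second formula.

\emph{Tail side.} The set $L(e)$ is the union of the sets $\{g\}\cup\bar R(g)=[g,q(g)]$ over the earlier siblings $g$ of $e$ in $Q$. Hence $L(e)=(a(e),e)$. As above, these edges span the vertices $[a(e),e-1]$, and an edge $g\notin L(e)\cup\{e\}$ touches this set in one of two ways.
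\begin{itemize}
\item We have $g>e$ and $a(g)\in[a(e),e-1]$. Then $a(g)$ is a $Q$-ancestor of $e$, so $a(g)=a(e)$ and $w(e,g)=-1$.
\item We have $g\le a(e)\le p(g)<e$. As before $g$ is an exit, now entered through its head.
\end{itemize}
The exits are thus those vertices on the path of $P$ from $a(e)$ to the root that are not $P$-ancestors of $e$. Every $P$-ancestor of $e$ is at most $a(e)$, and so lies on this path. The path therefore first meets these ancestors at $a'(e)$. It follows that the intervals $(a'(g),g]$ contributed by the exits tile $(a'(e),a(e)]$.
\end{proof}

\begin{cor}\label{cor:order}
Let $e\ne f$, and let $g\in\bbr{e,f}$ satisfy $w(e,g)=\check w(e,f)$. Then $e<f$ if and only if $\bbr{e,f}$ traverses $g$ from tail to head.
\end{cor}
\begin{proof}
Windings from $g$ along the path are nonnegative in both directions. If $g$ is traversed from tail to head, then $e\in\{g\}\cup\bar L(g)$ and $f\in\{g\}\cup\bar R(g)$, so $e\le g\le f$. Otherwise the roles of $e$ and $f$ are exchanged.
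\end{proof}

\begin{cor}\label{cor:triple}
If $\check w(f_1,f_3)\le\check w(f_1,f_2)-6$, then $f_1$ and $f_2$ have a common $Q$-ancestor whose subtree does not contain $f_3$.
\end{cor}
\begin{proof}
Consider the first edges of $\bbr{f_1,f_3}$ at which the winding from $f_1$ equals $\check w(f_1,f_3)+2$ and $\check w(f_1,f_3)+1$. By Fact~\ref{fact:w}(iii), one of them, say $g$, is traversed from head to tail. Then $f_1\in\bar R(g)$, while $f_3$ is on the tail side of $g$.

Since $w(f_1,g)\le\check w(f_1,f_2)-4$, the edge $g$ is not in $\bbr{f_1,f_2}$. So $f_2$ is on the head side of $g$. Each edge of $\bbr{g,f_2}$ lies in $\bbr{g,f_1}$ or in $\bbr{f_1,f_2}$. In the first case its winding from $g$ is nonnegative. In the second it is at least $4-3$, by Fact~\ref{fact:w}(ii). Thus $f_2\in\bar R(g)$, and Proposition~\ref{prop:records} finishes the proof.
\end{proof}

\subsection{Random intervals via conditioned Galton--Watson trees}\label{sec:gw}
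A \emph{labelled tree} is a finite rooted tree in which each individual has, for each $s\in\cS$, an ordered list of children with step $s$. Unless stated otherwise the root has label $0$. The label of a child is that of its parent plus its step. These are the validly labelled trees of \cite{ABA}.

Fix an edge $f$ of $M$. The \emph{children} of an edge $e\neq f$ are the other edges at its endpoint farther from $f$. We sort them into lists according to their turn from $e$, and order each list from inner to outer. We split $f$ into two roots $f^+$ and $f^-$, whose children are at the head and at the tail of $f$ respectively. This gives a pair $(T^+,T^-)$ of labelled trees with $n+1$ individuals in total, in which the label of $e$ is $w(f,e)$.

The next statement is a rooted form of the main bijection of \cite{FFN}. We include the short deduction from \eqref{eq:chapoton}.

\begin{prop}\label{prop:bij}
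For each of the two families, the map $(P,Q,f)\mapsto(T^+,T^-)$ is a bijection from intervals of size $n$ with a marked $f\in[n]$ to pairs of labelled trees with $n+1$ individuals.
\end{prop}
\begin{proof}
First consider general intervals. The pair $(T^+,T^-)$ determines the edge-rooted blossoming tree up to isomorphism. Corollary~\ref{cor:order} then recovers the numbering of the edges, and Proposition~\ref{prop:records} recovers $p$ and $q$. So the map is injective. The generating function of labelled trees satisfies $B=t(1-B)^{-3}$, and Lagrange inversion gives $[t^{n+1}]B^2=\frac2{n+1}\binom{4n+1}{n-1}$. This is $n$ times \eqref{eq:chapoton}, so the map is bijective.

A vertex $v\ge1$ of $M$ has an incoming edge if and only if it is a leaf of $P$. It has an outgoing edge if and only if it is not a leaf of $Q$. Vertex $0$ has no incoming edge. So the interval is synchronized precisely when no turn equals $0$.
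\end{proof}

Let $\Prob$ be the law of two independent Galton--Watson trees in which each individual has $\kappa$ independent lists, each of length $j$ with probability $\kappa(\kappa+1)^{-j-1}$. Each list has mean length $1/\kappa$, so the trees are critical. Let $N$ be their total size, and put $\Prob_n=\Prob(\,\cdot\mid N=n+1)$. All pairs of a given total size are equally likely. By Proposition~\ref{prop:bij}, if $f$ is uniform on $[n]$ and independent of $(P_n,Q_n)$, then $(T^+,T^-)$ has law $\Prob_n$.

We use the following result of Addario-Berry and Albenque \cite[Propositions 6.1 and 10.3]{ABA}, which they prove by partial symmetrization.

\begin{thm}\label{thm:snake}
Let $C_n$ and $Z_n$ be the height and the label along the contour of a uniformly random labelled tree with $n$ individuals, both parametrized by $[0,1]$. There is a constant $\gamma>0$ such that $(\gamma n^{-1/2}C_n,Z_n/\beta_n)\convdist(\be,Z)$ for the uniform topology.
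\end{thm}

\section{Explorations of the conditioned trees}\label{sec:explore}
An \emph{exploration} of $(T^+,T^-)$ starts with the two roots active. At each step $t=0,1,\dots$, one active individual is chosen, as a function of what has been revealed so far, and is \emph{processed}. Its lists are revealed, its $\xi_t$ children become active, and it ceases to be active. Let $\cF_t$ be generated by the first $t$ steps, and let $W_t$ be the number of active individuals after these steps. Under $\Prob$, the lists revealed at successive steps are independent and identically distributed until $W$ hits $0$, which happens at time $N$.

Let $N_j$ be the total size of $j$ independent trees. The identity $\Prob(N_j=m)=\frac jm\Prob(\xi_0+\dots+\xi_{m-1}=m-j)$, for an i.i.d.\ sequence $(\xi_t)$, and the local limit theorem give the standard estimates
\begin{equation}\label{eq:llt}
C^{-1}m^{-3/2}\le\Prob(N_j=m)\le Cm^{-3/2}\quad(j\in\{1,2\},\ m\ge j),\qquad \sup_{j}\Prob(N_j=m)\le C/m .
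\end{equation}

A \emph{window} is an integer interval $[iL,(i+1)L)$ such that $L$ is a power of two, $i\ge1$, and $(i+2)L\le n+1$.

\begin{fact}\label{fact:windows}
Every integer interval contained in $[1,n)$ is a disjoint union of windows, with at most four of each length.
\end{fact}
\begin{proof}
Singletons in $[1,n)$ are windows, so the maximal windows inside the interval partition it. Consider the dyadic parent of a maximal window of length $L$. Either it is not contained in the interval, which accounts for at most two windows, or its right end lies in $(n+1-2L,n]$, which accounts for at most two more.
\end{proof}

\begin{lem}\label{lem:cond}
Let $[t,t+L)$ be a window. Let $A\in\cF_{t+L}$ satisfy $\Prob(A\mid\cF_t)\le\rho\,\mathbf 1_{\{N>t\}}$. Then $\Prob_n(A)\le C(n/L)^{3/2}\rho$.
\end{lem}
\begin{proof}
We have $t\ge L$ and $n+1-t-L\ge L$. By the Markov property and \eqref{eq:llt},
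\[
\Prob(A,\,N=n+1)\le\Prob(N>t)\,\rho\,\sup_j\Prob(N_j=n+1-t-L)\le CL^{-1/2}\rho L^{-1}.
\]
Now divide by $\Prob(N=n+1)$.
\end{proof}

\begin{lem}\label{lem:mart}
Let $\varphi_t$ be $\cF_{t+1}$-measurable, with $\E[\varphi_t\mid\cF_t]=0$ under $\Prob$, with $|\varphi_t|\le1+\xi_t$ for $t<N$, and with $\varphi_t=0$ for $t\ge N$. Then $\E_n|\sum_t\varphi_t|\le C\sqrt n$.
\end{lem}
\begin{proof}
The offspring law has an exponential moment. So there is $\theta_0>0$ such that $\E[e^{\theta\varphi_t}\mid\cF_t]\le e^{C\theta^2}$ for $|\theta|\le\theta_0$. Let $S$ be the sum of the $\varphi$'s over a window $[t,t+L)$. Taking $\theta=\pm\theta_0/\sqrt L$ gives, for $y>0$,
\[
\Prob(|S|>y\sqrt L\mid\cF_t)\le Ce^{-\theta_0y}\,\mathbf 1_{\{N>t\}}.
\]
Lemma~\ref{lem:cond} then yields $\E_n|S|\le C\sqrt L\,(1+\log(n/L))$. By Fact~\ref{fact:windows}, the steps in $[1,n)$ contribute at most $C\sqrt n$ in total. The two remaining steps contribute at most $C\log(n+1)$, by the exponential tail of the offspring law and the lower bound in \eqref{eq:llt}.
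\end{proof}

\section{Labels approximate heights for random intervals}\label{sec:heights}
\subsection{Reflection by symmetrization}
Fix $(P,Q,f)$ and the associated pair $(T^+,T^-)$. For an individual $x$, put
\[
D(x)=D_f(x)=w(f,x)-\check w(f,x)\ge0 .
\]
By Fact~\ref{fact:w}(iii), the edges of $\bbr{f,x}$ at which $w(f,\cdot)$ is minimal are all traversed in the same direction. Call $x$ \emph{positive} if this direction is from head to tail, and \emph{negative} otherwise. The root $f^-$ is positive and $f^+$ is negative. Set
\[
z(x)=\begin{cases}D(x)&\text{if $x$ is positive,}\\-1-D(x)&\text{if $x$ is negative.}\end{cases}
\]
Let $(\tilde T^+,\tilde T^-)$ be obtained by exchanging the lists of steps $+1$ and $-1$, with their subtrees, at every negative individual. Give the root of $\tilde T^+$ label $-1$ and the root of $\tilde T^-$ label $0$. Let $X(j)$ be the number of individuals with $z(x)=j$. Let $X'$ be the number with $z(x)=0$ whose parent has $z=-1$.

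\begin{lem}\label{lem:reflect}
The map $(T^+,T^-)\mapsto(\tilde T^+,\tilde T^-)$ preserves $\Prob_n$, and the label of $x$ in the new pair is $z(x)$. Moreover,
\[
H_Q(f)=X(0),\qquad H_P(f)=1+X',
\]
and for every integer $r\ge1$,
\begin{equation}\label{eq:sandwich}
|\{e\in[n]:D_f(e)<r\}|\le\sum_{|j|\le r}X(j)\le1+|\{e\in[n]:D_f(e)\le r\}| .
\end{equation}
\end{lem}
\begin{proof}
Let $y$ be a child of $x$ with step $s$. If $D(x)+s\ge0$, then the running minimum is unchanged, $y$ has the same sign as $x$, and $D(y)=D(x)+s$. Otherwise $D(x)=0$ and $s=-1$. Then $y$ has the opposite sign to $x$, and $D(y)=0$. In both cases $z(y)-z(x)$ equals $s$ if $x$ is positive and $-s$ if $x$ is negative. So $z$ is the new labelling. The map is undone by exchanging the two lists at the individuals with negative label. It is therefore a bijection on pairs of a given size.

By Proposition~\ref{prop:records}, an edge $e\ne f$ is a $Q$-ancestor of $f$ if and only if $f\in\bar R(e)$. This says that $D(e)=0$ and that $\bbr{f,e}$ traverses $e$ from head to tail, which is to say that $z(e)=0$. The root $f^-$ accounts for the remaining unit of $H_Q(f)$. Similarly, $f\in R(e)$ if and only if, in addition, the running minimum decreases strictly at $e$. This happens exactly when the parent of $e$ has $z=-1$. Finally, \eqref{eq:sandwich} is immediate from the definition of $z$.
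\end{proof}

Thus the height of a uniform up-step of $Q_n$ has exactly the law of the number of zero labels in a pair of labelled trees. In similar models such counts are known to be of order $n^{3/4}$ \cite{BJ}. We need the following approximation, which we obtain from a discrete Tanaka formula.

\begin{prop}\label{prop:approx}
Let $f$ be uniform on $[n]$ and independent of $(P_n,Q_n)$. For every integer $r\ge1$,
\[
\E\Big|H_Q(f)-\frac1{2r+1}\sum_{|j|\le r}X(j)\Big|\le Cr\sqrt n,\qquad
\E\Big|H_P(f)-\frac{H_Q(f)}\kappa\Big|\le C\sqrt n .
\]
\end{prop}
\begin{proof}
Explore $(\tilde T^+,\tilde T^-)$, which has law $\Prob_n$, in breadth-first order. For bounded $F:\mathbb Z\to\mathbb R$, write $\Delta F(j)=F(j+1)-2F(j)+F(j-1)$. For both step sets, $\kappa^{-1}\sum_{s\in\cS}F(j+s)=F(j)+\Delta F(j)/\kappa$. To the step at which $x$ is processed, attach the quantity
\[
\sum_{y\text{ child of }x}F(z(y))-F(z(x))-\Delta F(z(x))/\kappa .
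\]
Under $\Prob$ it is conditionally centred, and its absolute value is at most $\|F\|_\infty(1+\xi_t)$. The sum of these quantities over all $x$ is $-F(0)-F(-1)-\kappa^{-1}\sum_jX(j)\Delta F(j)$. Lemma~\ref{lem:mart} therefore gives
\begin{equation}\label{eq:tanaka}
\E\Big|\sum_jX(j)\Delta F(j)\Big|\le C\|F\|_\infty\sqrt n .
\end{equation}
Take $F(j)=(r-|j|)(r+1-|j|)/(4r+2)$ for $|j|\le r$, and $F(j)=0$ otherwise. Then $\|F\|_\infty\le r$ and $\Delta F=(2r+1)^{-1}\mathbf 1_{[-r,r]}-\mathbf 1_{\{0\}}$. This proves the first bound.

Taking $F=\mathbf 1_{[0,\infty)}$ in \eqref{eq:tanaka} gives $\E|X(0)-X(-1)|\le C\sqrt n$. Finally, attach to each $x$ with $z(x)=-1$ the length of its list of step $+1$, minus $1/\kappa$. Lemma~\ref{lem:mart} gives $\E|X'-X(-1)/\kappa|\le C\sqrt n$, and the second bound follows.
\end{proof}

\subsection{Random finite-dimensional distributions}
\begin{prop}\label{prop:fdd}
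Proposition~\ref{prop:limit}\textup{(i)} holds. Fix $m$, and let $f_1,\dots,f_m$ be independent and uniform on $[n]$, independent of $Q_n$. The relative order of $f_1,\dots,f_m$ and the vector $(H_Q(f_i)/\alpha_n)_{i\le m}$ converge jointly in distribution to the restriction of $\prec$ to $[m]$ and the vector $(\Lambda(x_i))_{i\le m}$.
\end{prop}
\begin{proof}
Root $M$ at a further independent uniform edge $f_0$, and write $\ell(e)=w(f_0,e)$. By \eqref{eq:llt}, the size of the smaller of the two resulting trees is tight. Given its size, the larger tree is uniform, so Theorem~\ref{thm:snake} applies to it. By Skorokhod's theorem we may assume that the convergence there is almost sure.

For individuals $e,e'$ of the larger tree, let $\check\ell(e,e')$ be the least label on the genealogical path between them. As a function of the two contour times, $\check\ell/\beta_n$ converges uniformly to $\check Z$. Indeed, let $t_n\to t$, and choose an ancestor of the individual visited at time $t_n$ whose rescaled height tends to $y$. Any limit point of the times at which these ancestors are visited codes the ancestor of $t$ at height $y$. So labels along ancestral lines converge uniformly. Also, the height at which two lines separate is a minimum of the contour function.

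The genealogical path differs from $\bbr{e,e'}$ by at most one individual, whose label is within $1$ of that of its neighbours. So by Fact~\ref{fact:w}(ii),
\begin{equation}\label{eq:reroot}
\check w(e,e')=\check\ell(e,e')-\ell(e)+O(1),\qquad D_e(e')=\ell(e')-\check\ell(e,e')+O(1),
\end{equation}
with deterministic bounds on the errors.

The lower end of the tree edge traversed at a uniform contour time is a uniform non-root individual. So, outside an event of vanishing probability, we may sample $f_1,\dots,f_m$ using the same uniform times as $x_1,\dots,x_m$. Put $r=\lceil\eps\beta_n\rceil$ and
\[
\Lambda^n_\eps(f_i)=\frac1{\alpha_n(2r+1)}\sum_{|j|\le r}X(j),
\]
where $X$ is computed with root $f_i$. Given $\be$, $x_1$ and $x_2$, the variable $Z(x_2)-\check Z(x_1,x_2)$ is a reflected Brownian motion evaluated at a positive time, so it has no atom at $\eps$. Hence \eqref{eq:sandwich} and \eqref{eq:reroot} imply that $\Lambda^n_\eps(f_i)\to\Lambda_\eps(x_i)$ in probability. For fixed $\eps$ these variables are uniformly bounded. On the other hand, Proposition~\ref{prop:approx} gives
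\[
\limsup_{n\to\infty}\E|H_Q(f_i)/\alpha_n-\Lambda^n_\eps(f_i)|\le C\eps .
\]
It follows that $\E|\Lambda_\eps(x_i)-\Lambda_{\eps'}(x_i)|\le C(\eps+\eps')$, which proves Proposition~\ref{prop:limit}(i). It also follows that $H_Q(f_i)/\alpha_n\to\Lambda(x_i)$ in $L^1$.

In particular $\E H_Q(f_i)=o(n)$. So, with probability tending to one, the $f_i$ are distinct and none is a $Q$-ancestor of another. Next, if $\check Z(x_i,x_j)>\check Z(x_i,x_l)$, then by \eqref{eq:reroot} the hypothesis of Corollary~\ref{cor:triple} holds for $(f_i,f_j,f_l)$ with probability tending to one. A rooted binary shape is determined by its restrictions to triples of leaves. Thus, with probability tending to one, the subtree of $Q_n$ spanned by $f_1,\dots,f_m$ is binary and has shape $\cR_m$.

Finally, symmetrize $(Q_n,f_1,\dots,f_m)$. This changes neither the depths nor the shape. It orders the two branches at each branch point of the spanned subtree by an independent fair coin. By Lemma~\ref{lem:sym} it does not change the law, and the proposition follows.
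\end{proof}

\section{Tightness}\label{sec:tight}
The goal of this section is the following modulus of continuity.

\begin{prop}\label{prop:tight}
For all $\eps,\eta>0$ there is $\delta>0$ such that, for all large $n$, the following holds with probability at least $1-\eta$. We have $H_Q(n)\le\eps n^{3/4}$, and $d_Q(i,j)\le\eps n^{3/4}$ for all $0\le i<j\le n$ with $j-i\le\delta n$.
\end{prop}

We deduce it from the first part of the next lemma, which makes no reference to the plane order. The second part will be used for the lower path.

\begin{lem}\label{lem:holder}
\textup{(i)} For every $\eta>0$ there is $K$ such that, for all $n$, with probability at least $1-\eta$,
\begin{equation}\label{eq:holder}
H_Q(e)-H_Q(g)\le Kn^{1/4}\big(s(g)-s(e)\big)^{1/2}\quad\text{whenever $g$ is a $Q$-ancestor of $e$.}
\end{equation}
\textup{(ii)} With probability tending to one, $\partial(g)\le n^{2/3}$ for every non-leaf vertex $g$ of $Q_n$.
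\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Choose $K$ so that \eqref{eq:holder} fails with probability at most $\eta/2$. By Lemma~\ref{lem:sym}, it is enough to fix a tree satisfying \eqref{eq:holder} and to prove the conclusion for its symmetrization, with failure probability at most $\eta/2$. Put $r=\lceil\eps n^{3/4}\rceil$. Since $\eps$ is arbitrary, it suffices to obtain the bounds with $6r$ in place of $\eps n^{3/4}$.

Consider a path descending from $g$ to $e$. The descendants of $g$ that are neither on the path nor descendants of $e$ \emph{hang} from the path, on its left or on its right. We claim that, for a suitable $\delta$ and with the required probability, every descending path with at least $3r$ edges has more than $\delta n$ vertices hanging on each side.

The claim implies the proposition. Nothing hangs on the right of the path from $0$ to $n$, so $H_Q(n)<3r$. Let $i<j$ with $j-i\le\delta n$, and let $g$ be as in Fact~\ref{fact:PQ}. Remove $g$ from the paths from $g$ to $i$ and from $g$ to $j$. The vertices hanging on the right of the first path, or on the left of the second, all lie in $(i,j)$. So each of these paths has fewer than $3r$ edges, and $d_Q(i,j)\le6r$.

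To prove the claim, call a descending path with $r$ edges a \emph{segment} if its top has depth divisible by $r$ and its bottom has a descendant $r$ generations further down. Every descending path with at least $3r$ edges contains a segment. By \eqref{eq:holder}, the bottom of a segment has at least $(\eps/K)^2n$ descendants, and the tree has height at most $2Kn^{3/4}$. Distinct vertices of equal depth have disjoint subtrees. So there are at most $2(K/\eps)^3$ segments.

Fix an integer $J$, and choose in each segment $J$ edge-disjoint pieces with $\lfloor r/J\rfloor$ edges each. Put $\delta=\frac13(\eps/(2JK))^2$. By \eqref{eq:holder}, for large $n$ at least $3\delta n-r>2\delta n$ vertices hang from each piece. Reversing the permutations at the vertices of a piece, other than its bottom, exchanges its left and right. So each piece has more than $\delta n$ vertices on its left with probability at least $1/2$. These events are independent for the different pieces of a segment, and the same holds on the right. The claim therefore fails with probability at most $4(K/\eps)^32^{-J}$, which is less than $\eta/2$ for large $J$.
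\end{proof}

\subsection{Exploring the ancestors one block at a time}
The \emph{block} of an individual $x$ consists of $x$ and those of its descendants $y$ for which $w(x,g)\ge1$ for all $g\in\bbr{x,y}\setminus\{x\}$. By Proposition~\ref{prop:records}, it equals $[x,p(x)]$ if the children of $x$ are at its head, and $(a(x),x]$ if they are at its tail. Let $V$ be the size of the block of a root under $\Prob$. The proof of the following bound is postponed to the end of the section.

\begin{lem}\label{lem:laplace}
For $0<\lambda\le1$ we have $\E e^{-\lambda V}\le\exp(-\lambda^{3/4}/40)$.
\end{lem}

We now define an exploration that processes one block after another, each in breadth-first order, starting with the blocks of $f^+$ and $f^-$. It maintains the following property at the end of each block from the second on: the processed edges form an interval $(u,v]$, and they span the vertices $[u,v]$ of $M$. At such a time $v-u+1$ steps have been made. The property holds after the first two blocks, with $u=a(f)$ and $v=p(f)$.

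The active edges are then of two kinds. An edge $g>v$ is \emph{right-active} if $a(g)\in[u,v]$, and an edge $g\le u$ is \emph{left-active} if $p(g)\in[u,v]$. We proceed as follows.
\begin{itemize}
\item If some $g$ is right-active, then $a(g)$ is a $Q$-ancestor of $v+1$, so $v+1$ is also right-active. We process its block $[v+1,p(v+1)]$.
\item Otherwise, if some $g$ is left-active, then $u\le p(u)\le p(g)$, so $u$ is also left-active. We process its block $(a(u),u]$.
\end{itemize}
In both cases the property is preserved. The rule chooses the smallest right-active edge or, failing that, the largest left-active edge. By Corollary~\ref{cor:order}, the relative order of two revealed edges is a function of what has been revealed. So this is an exploration in the sense of Section~\ref{sec:explore}. Under $\Prob$, when a block starts, its size is independent of the past and has the law of $V$.

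Suppose the second rule is applied. All edges in $(u,v]$ have their tails in $[u,v]$, so they are $Q$-descendants of $u$. No edge is right-active, so $v+1$ is not such a descendant. Hence $v=q(u)$. The successive values of $u$ are $a(f),a(a(f)),\dots$, and we conclude that
\begin{equation}\label{eq:anc}
\text{for each $Q$-ancestor $g\ge1$ of $f$, a block starts at step $s(g)$, and $W_{s(g)}=\partial(g)$.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:holder}]
(i) Let $K'\ge1$. Fix a window $[t,t+L)$ and put $m=\lceil K'n^{1/4}L^{1/2}\rceil$. Let $A$ be the event that at least $m+1$ blocks start in this window. On $A$, the first $m$ of these blocks have total size at most $L$. Markov's inequality and Lemma~\ref{lem:laplace} with $\lambda=1/L$ give
\[
\Prob(A\mid\cF_t)\le\exp\big(1-K'(n/L)^{1/4}/40\big)\,\mathbf 1_{\{N>t\}} .
\]

Call the window \emph{bad} if some descending path of $Q_n$ contains $m+2$ vertices $g$ with $s(g)\in[t,t+L)$. The subtree of the lowest such vertex has at least $t\ge L$ vertices. By \eqref{eq:anc}, $A$ occurs whenever $f$ is one of them. So the window is bad with probability at most $(n/L)\Prob_n(A)$. There are at most $n/L$ windows of length $L$. By Lemma~\ref{lem:cond}, the probability that some window is bad is therefore at most
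\[
C\sum_{L}(n/L)^{7/2}\exp\big(-K'(n/L)^{1/4}/40\big),
\]
where $L$ runs over the powers of two up to $n$. This tends to zero as $K'\to\infty$, uniformly in $n$.

Suppose that no window is bad, and let $g$ be a $Q$-ancestor of $e$. Then $H_Q(e)-H_Q(g)$ is the number of vertices on the path from $g$ to $e$ whose subtree size lies in $[s(e),s(g))$. At most one of them has subtree size $n$. By Fact~\ref{fact:windows}, the number of the others is at most
\[
4\sum_{L\le s(g)-s(e)}\big(K'n^{1/4}L^{1/2}+2\big)\le CK'n^{1/4}\big(s(g)-s(e)\big)^{1/2}.
\]

(ii) Suppose a non-leaf vertex $g$ has $\partial(g)>n^{2/3}$. With conditional probability at least $1/n$, the edge $f$ is a descendant of $g$, and then $\max_tW_t>n^{2/3}$ by \eqref{eq:anc}. Under $\Prob$, the process $W$ is a stopped centred random walk whose steps have an exponential moment. So $\Prob(\max_{t\le n+1}W_t>n^{2/3})\le C\exp(-n^{1/3}/C)$. By \eqref{eq:llt}, the probability we wish to bound is at most $Cn^{5/2}\exp(-n^{1/3}/C)$.
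\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:laplace}]
Consider one Galton--Watson tree whose root has label $j\ge0$. Let $V_j$ be the number of individuals whose whole ancestral line, ends included, has labels at least $1$. Put $y_j=1-\E e^{-\lambda V_j}$. Then $y_0=0$, and $y_j$ is non-decreasing in $j$. The length of a list has generating function $x\mapsto(1+(1-x)/\kappa)^{-1}$. So $\E e^{-\lambda V}=e^{-\lambda}(1+y_1/\kappa)^{-1}\le e^{-y_1/4}$, and it suffices to prove that $y_1>\lambda^{3/4}/10$.

For $j\ge1$, the branching property gives
\[
-\log(1-y_j)=\lambda+\sum_{s\in\cS}\log(1+y_{j+s}/\kappa).
\]
Suppose that $y_j\le1/2$. Keeping only the term $s=1$ shows that $y_{j+1}\le\kappa y_j/(1-y_j)\le6y_j$. Using $-\log(1-y)\le y+y^2$ for $y\le1/2$, and $\log(1+y)\ge y-y^2/2$, we obtain
\[
y_{j+1}-2y_j+y_{j-1}\le\kappa\big(-\lambda+y_j^2+y_{j+1}^2/4\big)\le\kappa(-\lambda+10y_j^2).
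\]
The right-hand side is at most $-\lambda$ whenever $y_j\le\sqrt\lambda/5$.

Assume that $y_1\le\lambda^{3/4}/10$, and put $J=\lceil\lambda^{-1/4}\rceil\le2\lambda^{-1/4}$. By induction, for $1\le j\le J$ we have $y_j\le jy_1\le\sqrt\lambda/5$ and $y_{j+1}-y_j\le y_1-j\lambda$. For $j=J$ the last bound is negative. This contradicts monotonicity.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $G_n$ be the piecewise linear function on $[0,1]$ with $G_n(i/n)=H_Q(i)/\alpha_n$ for $0\le i\le n$. Define $G'_n$ from $H_P$ in the same way. By Proposition~\ref{prop:tight}, the sequence $(G_n)$ is tight in $C([0,1],\mathbb R)$, and any subsequential limit $G$ vanishes at $0$ and at $1$.

We identify $G$ by sampling it at uniform times, as in Aldous's work on continuum trees \cite{Aldous}. Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$, independent of everything else. Apply Proposition~\ref{prop:fdd} with $f_i=\lceil nU_i\rceil$, for every $m$. It shows that the relative order of $(U_i)_{i\ge1}$ and the sequence $(G(U_i))_{i\ge1}$ have the same joint law as $\prec$ and $(\Lambda(x_i))_{i\ge1}$.

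Apply the construction of Proposition~\ref{prop:limit}(ii) to the first of these pairs. The resulting piecewise linear functions converge uniformly to $G$ almost surely, by the Glivenko--Cantelli theorem and the continuity of $G$. Hence $h_m$ also converges uniformly almost surely, and its limit $h$ has the law of $G$. This proves Proposition~\ref{prop:limit}(ii), and shows that $G_n\convdist h$.

We turn to the lower path. By Fact~\ref{fact:PQ}, Proposition~\ref{prop:tight} and Lemma~\ref{lem:holder}(ii), the sequence $(G'_n)$ is tight as well. By Proposition~\ref{prop:approx},
\[
\E\Big[\frac1n\sum_{i=1}^n\big|G'_n(i/n)-G_n(i/n)/\kappa\big|\Big]\le Cn^{-1/4}.
\]
So in any joint subsequential limit the two continuous functions are in the ratio $1/\kappa$. Thus $(G'_n,G_n)\convdist(h/\kappa,h)$.

It remains to pass from depths to Dyck paths. The $i$'th up-step of $Q_n$ ends at time $2i-H_Q(i)$, at height $H_Q(i)$, and $\max_iH_Q(i)=o(n)$ in probability. Between the ends of the $i$'th and $(i+1)$'st up-steps, the path stays between $H_Q(i+1)-1$ and $\max(H_Q(i),H_Q(i+1))$. After the last up-step it stays below $H_Q(n)$. Tightness of $(G_n)$ now gives
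\[
\sup_{0\le t\le1}|Q_n(2nt)/\alpha_n-G_n(t)|\to0
\]
in probability. The same argument applies to $P_n$, and the theorem is proved. \qed

\begin{proof}[Proof of Corollary~\ref{cor:schnyder}]
By \cite{BB}, the contour path of one of the three trees has the law of $P_n$. Rotating the root around the outer face shows that the three trees have the same law. The two usual conventions for minimality differ by a reflection, which reverses the contour. This does not affect the limit, because the coins defining $h$ are fair. Finally, uniform convergence of rescaled contour functions implies Gromov--Hausdorff--Prokhorov convergence of the trees.
\end{proof}

\appendix
\section{Notes about constants}\label{sec:constants}
The offspring law of Section~\ref{sec:gw} has variance $\sigma^2=(\kappa+1)/\kappa$, and a uniform step has variance $2/\kappa$. Heights in the labelled tree are thus approximately $(2/\sigma)\sqrt n\,\be$. The label scale satisfies $\beta_n^2=(2/\kappa)(2/\sigma)\sqrt n$, so $c^4=\kappa(\kappa+1)/16$. This equals $3/4$ for general intervals and $3/8$ for synchronized intervals.

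If $U$ is uniform on $[0,1]$ and independent of $h$, then $h(U)$ has the law of $\Lambda(x_1)$. Let $B$ be an independent standard Brownian motion. By L\'evy's theorem,
\[
\E\Lambda_\eps(x_1)=\frac1{2\eps}\,\Prob\big(|B(d(x_1,x_2))|\le\eps\big),
\]
and $2d(x_1,x_2)$ has density $re^{-r^2/2}$ on $(0,\infty)$. Letting $\eps\to0$, we get
\[
\E\int_0^1h(t)\,\mathrm dt=\E\big[(2\pi d(x_1,x_2))^{-1/2}\big]=\frac{\Gamma(3/4)}{2^{1/4}\sqrt\pi}>0 .
\]

\end{document}
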